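\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\newenvironment{pfofclaim}{\noindent\textsc{Proof of the Claim:}}{\hfill$\Diamond$\medskip}
\numberwithin{equation}{section}

\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\F{\mathbb{F}}
\newcommand\cV{\mathcal{V}}
\newcommand\cI{\mathcal{I}}
\newcommand\cR{\mathcal{R}}
\newcommand\In{\operatorname{In}}
\newcommand\Out{\operatorname{Out}}
\newcommand\reach{\operatorname{reach}}
\newcommand\bad{\Phi^{\mathrm{bad}}}

\begin{document}
\title[A half-integral Erd\H{o}s-P\'osa theorem for directed even cycles]{A half-integral Erd\H{o}s-P\'osa theorem for\\ directed even cycles}
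\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that directed even cycles have the half-integral Erd\H{o}s-P\'osa property. That is, there is a function $f$ such that, whenever a directed graph has no set of at most $f(k)$ vertices meeting all directed even cycles, it has $k$ such cycles that together use each vertex at most twice. This answers a question of Gorsky, Kawarabayashi, Kreutzer, and Wiederrecht [STOC 2024], who proved the statement with four in place of two. The constant two is best possible. Our proof is algebraic, and the only deep result it uses is the directed grid theorem.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Erd\H{o}s and P\'osa~\cite{EP}, an undirected graph without $k$ disjoint cycles becomes a forest after the deletion of $O(k\log k)$ vertices. Such a duality can fail when the lengths of the cycles are restricted, and it does fail for odd cycles. Reed~\cite{Reed} recovered it for odd cycles by asking only for a \emph{half-integral packing}, a family in which no three members share a vertex. Gollin et al.~\cite{Gollin} extended his theorem to the cycles of length $\ell$ modulo $m$, for all $\ell$ and $m$.

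Much less is known in directed graphs. The duality for directed cycles was established by Reed, Robertson, Seymour, and Thomas~\cite{RRST}, and Reed's theorem has the following directed counterpart.

\begin{theorem}[Kawarabayashi, Kreutzer, Kwon, and Xie~\cite{KKKX}]\label{thm:odd}
For some function $f$, every directed graph without a half-integral packing of $k$ directed odd cycles has a set of at most $f(k)$ vertices meeting all directed odd cycles.
\end{theorem}

The authors of~\cite{KKKX} asked whether other residue classes behave in the same way. The first case is that of even cycles, and it is of a different nature. A closed walk of odd length contains an odd cycle, which lets one apply Menger's theorem in a double cover. A closed walk of even length need not contain an even cycle. Even deciding whether a directed even cycle exists is equivalent to P\'olya's permanent problem~\cite{VY}, which was solved by McCuaig~\cite{McCuaig} and by Robertson, Seymour, and Thomas~\cite{RST}. Building on that theory, Gorsky et al.\ developed a structure theorem and deduced the following.

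\begin{theorem}[Gorsky, Kawarabayashi, Kreutzer, and Wiederrecht~\cite{GKKW}]\label{thm:quarter}
For some function $f$, every directed graph has $k$ directed even cycles that use each vertex at most four times, or a set of at most $f(k)$ vertices meeting all directed even cycles.
\end{theorem}

They showed that four cannot be replaced by one, even in planar directed graphs, and asked whether it can be replaced by two. We prove that it can. Together with Theorem~\ref{thm:odd}, this answers the question of~\cite{KKKX} for the modulus two.

\begin{theorem}\label{thm:main}
There is a function $f:\mathbb N\to\mathbb N$ such that, for all $k$, every directed graph has a half-integral packing of $k$ directed even cycles or a set of at most $f(k)$ vertices meeting all directed even cycles.
\end{theorem}

We obtain $f(k)\le 4k\cdot f_{wall}(2^{O(k)})$, where $f_{wall}$ is the function of the directed grid theorem (Theorem~\ref{thm:grid}). The proof uses neither of the two theorems above, nor the structure theory of directed graphs without even cycles.

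\medskip
Here is an outline of the proof. We work with \emph{signed} directed graphs, in which each edge $e$ has a sign $\sigma(e)\in\F_2$, and a path or cycle is \emph{even} if its signs sum to zero. We may assume that the graph is \emph{subcubic}: all in-degrees and out-degrees are at most two, and all total degrees are at most three.

The main step is a theorem of Menger type. A \emph{network} is a subcubic signed directed graph with two disjoint, linearly ordered vertex sets $A$ and $B$. The vertices of $A$ are \emph{sources} and have in-degree zero, those of $B$ are \emph{sinks} and have out-degree zero, and each source or sink is incident with at most one edge. A \emph{cross} consists of two disjoint paths, from $a$ to $b'$ and from $a'$ to $b$, where $a<a'$ are sources and $b<b'$ are sinks. An \emph{obstruction} is an even cycle, an even path from $A$ to $B$, or a cross. An edge is \emph{live} if it lies on a walk from $A$ to $B$, and an obstruction is \emph{live} if all its edges are.

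\begin{theorem}\label{thm:network}
There is a nondecreasing function $z(k)=2^{O(k)}$ such that every network $H$ has a half-integral packing of $k$ obstructions, or a set $Z$ of at most $z(k)$ vertices such that the network $H-Z$ has no live obstruction.
\end{theorem}

In Section~\ref{sec:gf} we attach to a network an element $X$ of an exterior algebra in characteristic two. Its coefficients are power series in the edge variables, and each of their monomials is divisible by the monomial of an obstruction. The sign of a permutation is determined by its inversions, which are \emph{pairs} of entries, and as a result $X$ has degree at most four. We then look at the slice rank of the top component of $X$. If it is large, then a divided power of this component contains a product of $k$ obstructions. After clearing denominators, the divided power has degree at most two in every edge variable, so these obstructions form a half-integral packing (Section~\ref{sec:pack}). If the slice rank is small, then differentiating a slice decomposition shows that the slices come from a few vertices, and this leads to the set $Z$ (Section~\ref{sec:hit}).

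In Section~\ref{sec:main} we take a cylindrical wall that cannot be separated from the even cycles, and cut a band out of it. What remains is a network, and its obstructions can be completed to even cycles inside the band. The remaining difficulty is that even cycles may enter the band by edges outside the wall. We handle it by using nine bands and a second algebraic argument, based on matrices of corank three.

Several ingredients have a history. Encoding even cycles by odd permutations goes back to~\cite{VY}. Bj\"orklund, Husfeldt, and Kaski~\cite{BHK} used the resulting polynomial to find shortest even cycles, and Chen et al.~\cite{Chen} evaluate it directly in characteristic two. The quartic part of $X$ is an algebraic relative of the crossing parities of Tutte~\cite{Tutte} and Norine~\cite{Norine}. We also use Lindstr\"om's representation of linkages by vectors~\cite{Lind}, Tao's slice rank~\cite{Tao}, a regularization in the spirit of~\cite{GT}, and a tangent space argument in the spirit of~\cite{Flanders}. The choice of the wall follows the usual approach through brambles~\cite{ReedDTW,KKKX,GKKW}.

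\section{Preliminaries}\label{sec:prelim}

All walks, paths, and cycles are directed, and disjoint means vertex-disjoint. Directed graphs have no loops or parallel edges. We write $\In(Y)$ for the set of vertices outside $Y$ with an edge to $Y$, and $\Out(Y)$ for the set of those with an edge from $Y$. The members of a packing may repeat. This affects only the function $f$, since a half-integral packing of $2k$ cycles has at least $k$ distinct members.

Besides Menger's theorem, we use Rado's theorem~\cite{Rado}: finitely many sets of vectors have linearly independent representatives if, for each $j$, any $j$ of the sets together span a space of dimension at least $j$.

\subsection{Signs and degrees}\label{sec:signs}
Giving every edge the sign $1$ recovers the usual notion of an even cycle. \emph{Switching} at a vertex changes the signs of all incident edges, and preserves the parity of every cycle.

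To make a signed directed graph subcubic, replace each vertex by a binary in-tree that collects its incoming edges, a binary out-tree that distributes its outgoing edges, and an edge from the first root to the second. Give all new edges the sign $0$. Cycles correspond bijectively and keep their parities. Half-integral packings and vertex sets meeting all even cycles in the new graph give such objects in the old one. So it suffices to prove Theorem~\ref{thm:main} for subcubic signed directed graphs.

\subsection{Cylindrical walls}
A \emph{$(u,h)$-wall} is the union of disjoint cycles $C_1,\dots,C_u$, the \emph{columns}, and disjoint paths $P_1,\dots,P_{2h}$, the \emph{rows}, with the following properties. Each $C_i\cap P_j$ is a path with at least one edge, whose ends are called \emph{nails}. Each column meets the rows in the cyclic order $P_1,\dots,P_{2h}$. A row of odd index starts on $C_1$, meets the columns in increasing order, and ends on $C_u$. A row of even index runs in the opposite way. A \emph{cylindrical wall of order $w$} is a $(w,w)$-wall. Splitting its columns into groups and truncating its rows gives $\lfloor w/u\rfloor$ disjoint $(u,w)$-walls.

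The rows $P_{2j-1}$ and $P_{2j}$ form the $j$th \emph{level}. The \emph{band} on the levels $i,\dots,j$ consists of the rows $P_{2i-1},\dots,P_{2j}$ and the subpath of each column from $P_{2i-1}$ to $P_{2j}$. The first and last vertices of a column in the band are its \emph{entry} and its \emph{exit}.

\begin{lemma}\label{lem:band}
Let $N$ be a band of a wall $W$.
\begin{enumerate}[(1)]
\item $N$ is acyclic, and each of its edges lies on a path from the entry of $C_1$ to the exit of $C_1$. Disjoint paths in $N$ from entries to exits preserve the order of the columns.
\item If $N$ has at least $j$ levels, then any $j$ entries can be joined to any $j$ exits by disjoint paths in $N$.
\item If $W$ has no even cycle, then after switching all edges of $N$ have sign $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first sentence of (1) is immediate. The second holds because $N$ can be drawn in a disc with the entries in order along the top and the exits in order along the bottom.

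For (2), join the $i$th entry to the $i$th exit by changing column at most once. Use the odd row of the $(j+1-i)$th level of $N$ if the column index increases, and the even row of its $i$th level if it decreases. These paths are disjoint.

For (3), let $s$ and $t$ be the entry and exit of $C_1$. The rest of $C_1$ completes every path from $s$ to $t$ in $N$ to a cycle, so all these paths have the same parity. By (1), for each vertex $v$, all paths from $s$ to $v$ in $N$ have the same parity. Switch at the vertices where this parity is odd.
\end{proof}

\subsection{Well-linked sets}
A vertex set $T$ is \emph{well-linked} if for all $T_1,T_2\subseteq T$ of equal size there are $\abs{T_1}$ disjoint paths from $T_1$ to $T_2$. We need the directed grid theorem in the form used in~\cite{KKKX}.

\begin{theorem}[Kawarabayashi and Kreutzer, Theorem 7.1 of~\cite{KK}]\label{thm:grid}
There is a function $f_{wall}$ with the following property. If $T$ is a well-linked set of size $f_{wall}(w)$ in a directed graph, then the graph contains a cylindrical wall of order $w$ in which any $w$ nails are joined to $T$ by $w$ disjoint paths, and from $T$ by $w$ disjoint paths.
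\end{theorem}

We may assume that $f_{wall}$ is integral and nondecreasing, and that $f_{wall}(w)\ge w$.

\begin{lemma}\label{lem:haven}
Let $t=f_{wall}(w)$, and let $G$ be a signed directed graph. Suppose that for every set $Z$ of at most $2t$ vertices, exactly one strong component $D(Z)$ of $G-Z$ has an even cycle. Then $G$ has a cylindrical wall of order $w$ such that, whenever $\abs Z<w/2$, all its columns disjoint from $Z$ lie in $D(Z)$.
\end{lemma}
\begin{proof}
If $Z\subseteq Z'$, then $D(Z')\subseteq D(Z)$. Hence the members of $\mathcal B=\{D(Z):\abs Z\le t\}$ pairwise intersect. Let $T$ be a smallest set meeting all of them. Then $\abs T>t$.

Suppose that $T_1,T_2\subseteq T$ have equal size and that a smaller set $S$ meets all paths from $T_1$ to $T_2$. For $i=1,2$, some $D_i\in\mathcal B$ avoids $(T\setminus T_i)\cup S$, and so meets $T_i$. But $D_1\cup D_2$ is strongly connected and avoids $S$, a contradiction. So $T$ is well-linked. Apply Theorem~\ref{thm:grid} to $t$ of its vertices.

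Let $\abs Z<w/2$, and let $C$ be a column disjoint from $Z$. The set $Z'=Z\cup(T\cap V(D(Z)))$ has more than $t$ vertices, since otherwise $D(Z')$ would be a member of $\mathcal B$ avoiding $T$. So $D(Z)$ contains more than $\abs Z$ vertices of $T$. Since $C$ has at least $w$ nails, more than $\abs Z$ vertices of $T$ can be reached from $C$ in $G-Z$. As $T$ is well-linked, $D(Z)$ can be reached from $C$ in $G-Z$. By symmetry, $C$ can be reached from $D(Z)$.
\end{proof}

\subsection{Exterior algebras}
Let $\cV$ be a finite-dimensional vector space over a field of characteristic two. Its exterior algebra is commutative, and $v^2=0$ for $v\in\cV$. We view an element of degree $d$ as an alternating $d$-linear form on covectors. A product of two forms is evaluated by summing over all ways to split the arguments between the factors. Contraction with a covector $\theta$ is denoted by $\iota_\theta$.

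For a subspace $U$, let $(U)$ be the ideal it generates. A form lies in $(U)$ exactly when it vanishes on the annihilator of $U$. The \emph{slice rank} of a form $X$ is the least dimension of a subspace $U$ with $X\in(U)$. If $\varphi,\psi$ are independent vectors and $\varphi\psi Y=0$, then $Y\in(\varphi,\psi)$.

Let $X$ have positive even degree, over any commutative ring. Expand it in the monomial basis. The \emph{divided power} $\gamma_n(X)$ is the sum of all products of $n$ distinct terms of this expansion. Over $\mathbb Q$ it equals $X^n/n!$, and this gives the following rules over every ring. Divided powers commute with linear substitutions, and
\begin{gather*}
\gamma_n(X+Y)=\sum_{j=0}^n\gamma_j(X)\gamma_{n-j}(Y),\qquad \gamma_n(cX)=c^n\gamma_n(X),\\
\iota_\theta\gamma_{n+1}(X)=(\iota_\theta X)\gamma_n(X),\qquad \gamma_n(vY)=0\quad\text{for a vector $v$ and $n\ge2$}.
\end{gather*}

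\section{Lemmas on the generating function of a network}\label{sec:gf}

Let $H$ be a network with vertex set $V$. Vertices outside $A\cup B$ are \emph{inner}. A \emph{configuration} is a disjoint union $J$ of cycles and paths from $A$ to $B$, possibly empty. Identifying the $i$th source of $J$ with its $i$th sink, for each $i$, turns $J$ into a union of disjoint cycles. We call $J$ \emph{bad} if an odd number of these cycles are even.

If $J$ has no cross, then each of its paths closes up by itself. So every bad configuration contains an obstruction. Conversely, every obstruction contains a bad configuration, because a cross of two odd paths closes up to a single even cycle.

Take a variable $x_e$ for each edge, and let $\F=\F_2(x_e:e\in E(H))$. Let $\cV=\cV_A\oplus\cV_B$, where $\cV_A$ has a basis $(\xi_a)_{a\in A}$ and $\cV_B$ has a basis $(\eta_b)_{b\in B}$ over $\F$. The exterior algebra of $\cV$ is bigraded accordingly. The \emph{weight} of a configuration is the product of the $x_e$, $\xi_a$, and $\eta_b$ over its edges, sources, and sinks. Let $\Phi$ be the total weight of all configurations, let $\bad$ be that of the bad ones, and put
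\[X=X(H)=\bad/\Phi .\]
Let $X_d$ be the component of degree $d$. It has bidegree $(d/2,d/2)$. Since $\Phi$ has constant term $1$, the coefficients of $X$ are power series in the $x_e$. They lie in the ideal $\cI$ generated by the monomials $\prod_{e\in E(O)}x_e$, where $O$ ranges over the obstructions. Deleting edges from $H$ amounts to setting their variables to zero in $X$.

Let $K$ be the $V\times V$ matrix with diagonal entries $1$, with entry $x_e$ at each edge $e=(p,q)$, and with zeros elsewhere. Put $\Delta=\det K$ and $g=K^{-1}$, so that $g_{vw}$ is the generating function of the walks from $v$ to $w$. For $v\in V$, define
\[\varphi_v=\sum_{a\in A}g_{av}\xi_a,\qquad \psi_v=\sum_{b\in B}g_{vb}\eta_b .\]
An edge $(p,q)$ is live exactly when $\varphi_p$ and $\psi_q$ are nonzero. Jacobi's identity
\begin{equation}\label{eq:jacobi}
\Delta\cdot\det g[S,T]=\pm\det K[V\setminus T,V\setminus S]
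\end{equation}
holds for all $S,T\subseteq V$ of equal size. For $S\subseteq A$ and $T\subseteq B$, the terms of the right side correspond to the configurations with source set $S$ and sink set $T$. Thus $\Phi=\Delta\prod_{a,b}(1+g_{ab}\xi_a\eta_b)$.

A \emph{position} is an edge or a pair $(v,v)$ with $v$ inner. Let $K_e$ be the entry of $K$ at a position $e=(p,q)$, let $\partial_e$ be the derivative with respect to it, and let $\omega_e=K_e\varphi_p\psi_q$. For diagonal positions we regard $K_{vv}$ as a variable while differentiating; the weight of a configuration then has a factor $K_{vv}$ for each inner vertex $v$ that it misses. We have $\partial_e\Delta=g_{qp}\Delta$ and $\partial_eg_{vw}=g_{vp}g_{qw}$, and therefore
\begin{equation}\label{eq:der}
\partial_e\varphi_v=g_{qv}\varphi_p,\qquad \partial_e\psi_v=g_{vp}\psi_q,\qquad \partial_e\Phi=(g_{qp}+\varphi_p\psi_q)\Phi .
\end{equation}
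Order the inner vertices arbitrarily, and put them after the sources and after the sinks. Positions $(p,q)$ and $(p',q')$ form an \emph{inversion} if $p<p'$ and $q>q'$.

\begin{lemma}\label{lem:quartic}
With the entries $K_{vv}$ at inner vertices regarded as variables,
\begin{equation}\label{eq:bad}
\bad=\sum_{\text{inversions }\{e,e'\}}K_eK_{e'}\,\partial_e\partial_{e'}\Phi+\sum_{e\in E(H)}(\sigma(e)+1)\,K_e\,\partial_e\Phi .
\end{equation}
Consequently $X=X_0+X_2+X_4$, and $X_4=\sum_{\text{inversions }\{e,e'\}}\omega_e\omega_{e'}$.
\end{lemma}
\begin{proof}
Let $J$ be a configuration that closes up to $c$ cycles. Its edges, together with the diagonal positions of the inner vertices it misses, describe a permutation of parity $\abs{E(J)}+c$. This is also the parity of the number of inversions among these positions. The number of even cycles has the parity of $c+\sum_{e\in E(J)}\sigma(e)$. So $J$ is bad exactly when the number of inversions plus $\sum_{e\in E(J)}(\sigma(e)+1)$ is odd. This proves~\eqref{eq:bad}.

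By~\eqref{eq:der}, $K_e\partial_e\Phi/\Phi$ has degree at most two, and $K_eK_{e'}\partial_e\partial_{e'}\Phi/\Phi$ equals $\omega_e\omega_{e'}$ plus terms of degree at most two.
\end{proof}

\begin{lemma}\label{lem:top}
Let $d\in\{0,2,4\}$, suppose that $X_j=0$ for all $j>d$, and let $e=(p,q)$ be an edge.
\begin{enumerate}[(1)]
\item If $d>0$, then $\partial_eX_d\in(\varphi_p,\psi_q)$.
\item If $d=0$ and $e$ is live, then $X$ does not depend on $x_e$.
\item If $d=2$, then $\Delta^2\gamma_k(X_2)$ has degree at most two in $x_e$, for every $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
An edge that is not live can occur in a configuration only on a cycle that is disjoint from all live edges. So $\Phi$ factors as the generating function of the live edges times a scalar one for the other edges, and $X$ is the sum of the two corresponding quotients. In particular, $X_2$ and $X_4$ depend only on live edges. We may therefore assume that $e$ is live.

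Write $\varphi=\varphi_p$ and $\psi=\psi_q$, and replace $x_e$ by $x_e+t$. Both $\Phi$ and $\bad=\Phi X$ are affine in $x_e$. By~\eqref{eq:der}, $X$ becomes
\begin{equation}\label{eq:shift}
X+\frac{t\,\partial_eX}{1+tg_{qp}+t\varphi\psi}=X+\rho\,\partial_eX+\rho^2\varphi\psi\,\partial_eX,\qquad\text{where }\rho=\frac{t}{1+tg_{qp}} .
\end{equation}
The component of degree $d+2$ must still vanish, so $\varphi\psi\,\partial_eX_d=0$. This gives (1). For $d=0$ it gives $\partial_eX=0$, and then (2) follows from~\eqref{eq:shift}.

For (3), write $\partial_eX_2=\varphi\alpha+\psi\alpha'$. Then $X_2$ becomes $X_2+Y$, where
\[Y=\varphi(\rho\alpha+\rho^2\psi\,\partial_eX_0)+\rho\psi\alpha' .\]
We have $\gamma_2(Y)=\rho^2\varphi\alpha\psi\alpha'$ and $\gamma_j(Y)=0$ for $j\ge3$. So $\gamma_k(X_2+Y)$ has degree at most two in $\rho$. Since $\Delta$ becomes $\Delta(1+tg_{qp})$, the product $\Delta^2\gamma_k(X_2)$ becomes a polynomial of degree at most two in $t$.
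\end{proof}

\section{Large slice rank and half-integral packings}\label{sec:pack}

All our packings come from one observation. Suppose that a monomial in $\cI^k$ has degree at most two in each variable. Then there are $k$ obstructions that use each edge at most twice. At each non-isolated vertex of a network, some edge is used by all obstructions through that vertex. So these obstructions form a half-integral packing.

It would be natural to look for such a monomial in $\Delta^2\gamma_k(X_4)$. However, if $X_4$ is a product of two forms of degree two, then $\gamma_2(X_4)=0$, however large the slice rank is. To get around this we compute modulo powers of two.

Let $\cR$ be the localization of $\mathbb Z[x_e:e\in E(H)]$ at the prime ideal $(2)$, so that $\cR/2\cR=\F$. A form $Y$ of degree four over $\F$ is \emph{$k$-rich} if it has a lift $\widetilde Y$ over $\cR$ such that, for some $n\ge k$, the form $\gamma_n(\widetilde Y)$ is not divisible by $2^{n-k+1}$. The choice of the lift does not matter, because
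\begin{equation}\label{eq:lift}
\gamma_n(\widetilde Y+2Y')=\sum_{j=0}^n2^{n-j}\gamma_j(\widetilde Y)\gamma_{n-j}(Y').
\end{equation}
If $\gamma_k(Y)\ne0$, then $Y$ is $k$-rich. If the image of $Y$ under a linear substitution is $k$-rich, then so is $Y$, as the substitution can be lifted to $\cR$.

\begin{lemma}\label{lem:rich}
If $X_4$ is $k$-rich, then $H$ has a half-integral packing of $k$ obstructions.
\end{lemma}
\begin{proof}
In this proof, define $K$, $\Delta$, $g$, $\varphi_v$, $\psi_v$, and $\omega_e$ by the same formulas over $\mathbb Z$. By Lemma~\ref{lem:quartic}, the sum $\widetilde X=\sum\omega_e\omega_{e'}$ over all inversions is a lift of $X_4$. Its coefficients are also power series over $\mathbb Z$. Choose $n\ge k$ such that $\gamma_n(\widetilde X)$ is not divisible by $2^{n-k+1}$.

The form $\Delta^2\gamma_n(\widetilde X)$ is a sum of terms
\[\pm\prod_{i=1}^{2n}K_{e_i}\cdot\Bigl(\Delta\prod_{i=1}^{2n}\varphi_{p_i}\Bigr)\Bigl(\Delta\prod_{i=1}^{2n}\psi_{q_i}\Bigr),\qquad e_i=(p_i,q_i).\]
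In a nonzero term, the $p_i$ are distinct and the $q_i$ are distinct. By~\eqref{eq:jacobi}, the coefficients of the first bracket are, up to sign, minors of $K$ avoiding the rows $p_i$, and those of the second are minors avoiding the columns $q_i$. So the coefficients of $\Delta^2\gamma_n(\widetilde X)$ are polynomials of degree at most two in each variable. As $\Delta$ is a unit of $\cR$, some monomial occurs in them with a coefficient not divisible by $2^{n-k+1}$.

The coefficients of $X_4$ lie in $\cI$. So $\widetilde X=Y+2Y'$, where $Y$ and $Y'$ have integral power series as coefficients and all monomials of $Y$ lie in $\cI$. The monomials of $\gamma_j(Y)$ lie in $\cI^j$. By~\eqref{eq:lift}, the monomial we found lies in $\cI^k$.
\end{proof}

\begin{lemma}\label{lem:rank}
A form $Y$ of degree four over $\F$ that is not $k$-rich has slice rank at most $2^{O(k)}$.
\end{lemma}
\begin{proof}
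We may assume that $Y\neq0$. Since $\gamma_k(Y)=0$, there is $n$ with $1\le n<k$ such that $\Pi=\gamma_n(Y)\ne0$ and $\gamma_{n+1}(Y)=0$. Then $(\iota_\theta Y)\Pi=0$ for every covector $\theta$. Fix covectors $\varepsilon_1,\dots,\varepsilon_{4n}$ on which $\Pi$ is nonzero. Let $L$ be the space of covectors $\theta$ such that $Y$ vanishes on $\theta$ and any three of the $\varepsilon_i$, and $\Pi$ vanishes on $\theta$ and any $4n-1$ of them. It has codimension $O(k^3)$.

For $\theta_0,\dots,\theta_3\in L$, evaluate $(\iota_{\theta_0}Y)\Pi$ on $\theta_1,\theta_2,\theta_3,\varepsilon_1,\dots,\varepsilon_{4n}$. Only the terms in which $Y$ receives none or two of the $\varepsilon_i$ survive. Hence
\begin{equation}\label{eq:pairs}
Y(\theta_0,\theta_1,\theta_2,\theta_3)=\beta(c_{01},c_{23})+\beta(c_{02},c_{13})+\beta(c_{03},c_{12}),\qquad c_{ij}=c(\theta_i,\theta_j),
\end{equation}
for a bilinear form $\beta$ on $\F^s$ and an alternating bilinear map $c:L\times L\to\F^s$, where $s=2\binom{4n}2$. The coordinates of $c$ are the contractions of $Y$ with two of the $\varepsilon_i$ and those of $\Pi$ with all but two.

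Let $m=2s(2^{k+1}+s)$. For $L'\subseteq L$, let $S(L')$ be the span of $c(L'\times L')$. By passing at most $s$ times to a subspace of codimension at most $m$, we find $L'\subseteq L$ such that $S(L'')=S(L')$ for every $L''\subseteq L'$ of codimension at most $m$ in $L'$. Put $S=S(L')$. If $\beta$ vanishes on $S\times S$, then $Y$ vanishes on $L'$, and its slice rank is at most $O(k^3)+sm=2^{O(k)}$. We assume otherwise and show that $Y$ is $k$-rich.

Two pairs of covectors are \emph{orthogonal} if $c$ vanishes whenever one argument comes from each pair. Orthogonality to a given pair amounts to at most $2s$ linear conditions. Let $\lambda_1,\dots,\lambda_N\in S$, where $N\le2^{k+1}$. We choose, one at a time, mutually orthogonal pairs $(\theta_i,\theta_i')$ in $L'$ with $c(\theta_i,\theta'_i)=\lambda_i$. To find the next one, greedily choose at most $s$ auxiliary pairs $(\alpha_j,\alpha'_j)$ whose values under $c$ form a basis of $S$ and which are orthogonal to each other and to the earlier pairs. This is possible by the choice of $m$. Suitable scalars $a_j$ then give the pair $(\sum a_j\alpha_j,\sum\alpha'_j)$ any prescribed value in $S$.

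Apply the linear map $\cV\to\F^{2N}$ with coordinates $\theta_1,\theta_1',\dots,\theta_N,\theta'_N$. Let $\zeta_i$ be the product of the $i$th pair of basis vectors of $\F^{2N}$. By~\eqref{eq:pairs}, the image of $Y$ is
\[Y^*=\sum_{i<j}\beta(\lambda_i,\lambda_j)\,\zeta_i\zeta_j .\]
Suppose first that $\beta(\lambda,\lambda)\ne0$ for some $\lambda\in S$. Take $N=2k$ and all $\lambda_i$ equal to $\lambda$. The complete graph on $2k$ vertices has an odd number of perfect matchings, so $\gamma_k(Y^*)=\beta(\lambda,\lambda)^k\zeta_1\cdots\zeta_{2k}\ne0$.

Otherwise there are $\lambda,\mu\in S$ with $\beta(\lambda,\mu)=1$ and $\beta(\lambda,\lambda)=\beta(\mu,\mu)=0$. Let $h=2^k-1$, and take $h$ copies of $\lambda$ followed by $h$ copies of $\mu$. Then $Y^*=(\zeta_1+\dots+\zeta_h)(\zeta_{h+1}+\dots+\zeta_{2h})$. The $h$th divided power of its obvious lift is $h!\,\zeta_1\cdots\zeta_{2h}$, and the exponent of $2$ in $h!$ is $h-k$. In both cases $Y^*$ is $k$-rich, and hence so is $Y$.
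\end{proof}

\begin{proposition}\label{prop:pack}
Suppose that $H$ has no half-integral packing of $k$ obstructions. Then $X_4$ has slice rank at most $2^{O(k)}$. If $X_4=0$, then $X_2$ has slice rank less than $k$.
\end{proposition}
\begin{proof}
The first statement follows from Lemmas~\ref{lem:rich} and~\ref{lem:rank}. If $X_4=0$, then by Lemma~\ref{lem:top}(3) every monomial of $\Delta^2\gamma_k(X_2)$ has degree at most two in each variable. It also lies in $\cI^k$. Hence $\gamma_k(X_2)=0$. Now write $X_2=v_1v_1'+\dots+v_jv_j'$ with $2j$ independent vectors. Then $j<k$.
\end{proof}

\section{Small slice rank and hitting sets}\label{sec:hit}

For a vertex set $P$, let $\varphi(P)$ and $\psi(P)$ be the spans of the vectors $\varphi_v$ and $\psi_v$ with $v\in P$. We first show that slices can be replaced by vectors of this kind.

\begin{lemma}\label{lem:real}
Let $d\in\{2,4\}$. Suppose that $X_j=0$ for $j>d$ and that $X_d$ has slice rank at most $r$. Then $X_d\in(\varphi(P)+\psi(P))$ for some set $P$ of $O(r^4)$ vertices.
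\end{lemma}
\begin{proof}
We may assume that $X_d\neq0$, so that $H$ has an edge and $\F$ is infinite. We maintain a set $P$ and a space $U$ with $X_d\in(T+U)$, where $T=\varphi(P)+\psi(P)$ and $U$ is spanned by vectors $u_1,\dots,u_s$, each lying in $\cV_A$ or in $\cV_B$. Projecting the slices to $\cV_A$ and $\cV_B$, we can start with $P=\emptyset$ and $s\le2r$. It suffices to show that, if $s\ge1$, we can decrease $s$ by adding $O(s^3)$ vertices to $P$.

Choose bihomogeneous forms $Y_i$ such that $u_iY_i$ has the bidegree of $X_d$ and
\begin{equation}\label{eq:slices}
X_d\equiv\sum_{i=1}^su_iY_i\pmod{(T)} .
\end{equation}
For an edge $e=(p,q)$, let $U_e=T+U+\langle\varphi_p,\psi_q\rangle$.

Suppose that the $Y_i$ are linearly dependent modulo $(U_e)$ for some $e$. Taking bihomogeneous parts, we may assume that $Y_1+\sum_{i>1}\lambda_iY_i\in(U_e)$, where $\lambda_i\neq0$ only if $u_i$ lies in the same summand of $\cV$ as $u_1$. The right side of~\eqref{eq:slices} equals
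\[u_1\Bigl(Y_1+\sum_{i>1}\lambda_iY_i\Bigr)+\sum_{i>1}(u_i+\lambda_iu_1)Y_i .\]
As $u_1^2=0$, we can add $p$ and $q$ to $P$ and replace $U$ by the span of the vectors $u_i+\lambda_iu_1$ with $i>1$. So we assume from now on that the $Y_i$ are independent modulo $(U_e)$ for every edge $e$.

\begin{claim}\label{cl:syzygy}
There is a space $U^+\supseteq T+U$ with $\dim(U^+/T)=O(s^3)$ such that the following hold for all vectors $w_1,\dots,w_s$ and all edges $e=(p,q)$. If $\sum w_iY_i\in(U_e)$, then each $w_i$ lies in $U^++\langle\varphi_p,\psi_q\rangle$. If $\sum w_iY_i\in(T+U)$, then each $w_i$ lies in $U^+$.
\end{claim}
\begin{pfofclaim}
Let $L$ and $L_e$ be the annihilators of $T+U$ and $U_e$. The $Y_i$ are independent forms of degree at most three on $L_e$. So they are already independent on the span of some $3s$ covectors in $L_e$, and hence on the span of $3s$ generic ones. Let $E$ be spanned by $3s+2$ generic covectors in $L$. Since $L_e$ has codimension at most two in $L$, we can project the first $3s$ of them into $L_e$ along the remaining ones, and obtain generic covectors of $L_e$ that lie in $E$. There are finitely many edges, so one choice of $E$ makes the $Y_i$ independent on $E\cap L_e$ for all $e$.

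Let $U^+$ be spanned by $T+U$ and the vectors obtained by contracting some $Y_i$ with $d-2$ elements of $E$. Suppose that $\sum w_iY_i\in(U_e)$, and let $\theta$ annihilate $U^++\langle\varphi_p,\psi_q\rangle$. Evaluate $\sum w_iY_i$ on $\theta$ and $\varepsilon_1,\dots,\varepsilon_{d-1}\in E\cap L_e$. All terms in which $Y_i$ receives $\theta$ vanish, so
\[\sum_i\theta(w_i)\,Y_i(\varepsilon_1,\dots,\varepsilon_{d-1})=0 .\]
Thus $\theta(w_i)=0$ for all $i$. The second statement follows in the same way, with $E$ in place of $E\cap L_e$.
\end{pfofclaim}

By the symmetry between sources and sinks, we may assume that $u:=u_1$ lies in $\cV_A$. Write $u=\sum_a\alpha_a\xi_a$, and let $S$ be the projection of $U^+$ to $\cV_A$.

Apply $\partial_e$ to~\eqref{eq:slices}, where $e=(p,q)$. By~\eqref{eq:der}, $\partial_e$ maps $(T)$ into $(U_e)$, and $\partial_eX_d\in(U_e)$ by Lemma~\ref{lem:top}(1). So $\sum(\partial_eu_i)Y_i\in(U_e)$. By Claim~\ref{cl:syzygy} there is a scalar $c_e$ with
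\begin{equation}\label{eq:ce}
x_e\partial_eu\equiv c_e\varphi_p\pmod S .
\end{equation}

For a vertex $v$, let $\delta_v$ be the derivation that fixes $x_e$ for each edge $e$ incident with $v$, fixes $\xi_v$ or $\eta_v$ if $v$ is a source or a sink, and sends all other generators to zero. The weight of a configuration contains zero or two of the fixed generators, so $\delta_vX_d=0$. The same count for walks shows that $\delta_v$ sends each $\varphi_w$ and each $\psi_w$ to itself or to zero. Applying $\delta_v$ to~\eqref{eq:slices} gives $\sum(\delta_vu_i)Y_i\in(T+U)$, so $\delta_vu\in S$ by Claim~\ref{cl:syzygy}. By~\eqref{eq:ce}, the vector
\[y_v=\alpha_v\xi_v+\sum_{e=(p,q)\text{ incident with }v}c_e\varphi_p\]
lies in $S$, where the first term is present only when $v$ is a source. Moreover, $y_v$ lies in the span of at most two vectors $\varphi_w$. Indeed, if $v$ is a source, then $y_v$ is a multiple of $\varphi_v=\xi_v$. Otherwise $v$ has at most two in-neighbours, and $\varphi_v$ is a combination of their vectors.

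Starting from $P'=P$, add two vertices to $P'$ as long as doing so can increase $\dim(S\cap\varphi(P'))$. Since $\varphi(P)\subseteq S$, this stops after at most $\dim(U^+/T)=O(s^3)$ steps. At that point $y_v\in\varphi(P')$ for every $v$. Each edge contributes twice to $\sum_vy_v$, and so
\[u=\sum_vy_v\in\varphi(P').\]
We can now replace $P$ by $P'$ and discard $u_1$.
\end{proof}

Deleting $P$ need not make $X_d$ vanish, but deleting four cuts derived from $P$ does.

\begin{lemma}\label{lem:delete}
Let $d\in\{2,4\}$. If $X_d(H)\in(\varphi(P)+\psi(P))$, then $X_d(H-Z)=0$ for some set $Z$ of at most $24\abs P$ vertices.
\end{lemma}
\begin{proof}
We repeat the following step, in which $\varphi'$ and $\psi'$ denote the vectors of the network $H-Y$.

\begin{claim}\label{cl:step}
Suppose that $X_d(H)\in(\varphi(P))^i+(\psi(Q))$, where $i\ge1$. Then there are sets $Y,P',Q'$ with
\[X_d(H-Y)\in(\varphi'(P'))^{i+1}+(\psi'(Q'))\]
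and $\abs Y\le\abs P$, $\abs{P'}\le2\abs P$, $\abs{Q'}\le\abs Q+2\abs P$. If $Q$ is empty, then so is $Q'$.
\end{claim}
\begin{pfofclaim}
Let $\reach(Y)$ be the set of vertices reachable from $A\setminus Y$ in $H-Y$. Among the sets $Y$ of size at most $\abs P$ meeting all paths from $A$ to $P$, choose one minimizing $\abs Y+\abs{\reach(Y)}$. For a nonempty set $Y_0\subseteq Y\setminus A$, we show that
\begin{equation}\label{eq:surplus}
\dim\varphi'(\In(Y_0)\setminus Y)>\abs{Y_0}.
\end{equation}
The ends of disjoint paths starting in $A\setminus Y$ have independent vectors $\varphi'$, as one sees by setting the variables on the paths to $1$ and all others to $0$. So if~\eqref{eq:surplus} fails, then by Menger's theorem a set $Y_1\subseteq\reach(Y)$ of size at most $\abs{Y_0}$ meets all paths from $A$ to $\In(Y_0)$ in $H-Y$. The set $(Y\setminus Y_0)\cup Y_1$ then meets all paths from $A$ to $Y$, and its reachable set lies in $\reach(Y)\setminus Y_1$. This contradicts the choice of $Y$.

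Put $P'=\In(Y)$. Put $Q'=(Q\cup\Out(Y))\setminus Y$ if $Q\ne\emptyset$, and $Q'=\emptyset$ otherwise. For $y\in Y\setminus A$, let
\[v_y=\sum_{e=(w,y),\ w\notin Y}x_e\varphi'_w ,\]
and let $U$ be the span of these vectors. Splitting walks at their first vertex in $Y$ shows that $\varphi(P)\subseteq U+\langle\xi_y:y\in Y\cap A\rangle$. Splitting them at their last vertex in $Y$ shows that $\psi(Q)\subseteq\psi'(Q')+\langle\eta_y:y\in Y\cap B\rangle$. The larger spaces do not involve the variables of edges with tail in $Y$. Set those variables to zero, and also set $\xi_y$ and $\eta_y$ to zero for $y\in Y$. This gives
\[X_d(H-Y)\in(U)^i+(\psi'(Q')).\]

Work modulo $(\psi'(Q'))$, and suppose that $X_d(H-Y)\notin(\varphi'(P'))^{i+1}$. Let $\F'$ be the field generated by the variables of $H-Y$. Choose a basis over $\F'$ that extends a basis of $\varphi'(P')$. Since $U\subseteq\varphi'(P')$, some term of $X_d(H-Y)$ has exactly $i$ factors in $\varphi'(P')$. Contract with the covectors dual to its other $d-i$ factors. They vanish on $U$, so the result is a nonzero element of the $i$th exterior power of $U$. After $i-1$ more contractions we have a nonzero vector $v\in U$ with coefficients in $\F'$.

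By~\eqref{eq:surplus} and Rado's theorem, each $y\in Y\setminus A$ has an in-neighbour $w(y)\notin Y$ such that $v$ and the vectors $\varphi'_{w(y)}$ are independent. The variables of the edges entering $Y$ are algebraically independent over $\F'$, and they can be specialized to make $v_y=\varphi'_{w(y)}$ for all $y$. So $v\prod_yv_y\ne0$, contradicting $v\in U$.
\end{pfofclaim}

Let $p=\abs P$, and apply Claim~\ref{cl:step} twice, starting with $i=1$ and $Q=P$. This deletes at most $p+2p$ vertices. Since $X_d$ has degree at most two in the $\xi_a$, the third power of the first ideal contributes nothing. So in the resulting network $X_d\in(\psi(Q))$ for a set $Q$ of size at most $7p$. Now apply the claim twice more, with the roles of sources and sinks exchanged and the other set empty. This deletes at most $7p+14p$ vertices and leaves $X_d=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
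Suppose that $H$ has no half-integral packing of $k$ obstructions. By Proposition~\ref{prop:pack} and Lemmas~\ref{lem:real} and~\ref{lem:delete} with $d=4$, we can delete $2^{O(k)}$ vertices so that $X_4=0$. Apply the same three results to the new network with $d=2$. After $O(k^4)$ more deletions we have a network $H-Z$ with $X_4=X_2=0$.

By Lemma~\ref{lem:top}(2), $X(H-Z)$ does not depend on the variables of live edges. Let $H'$ be obtained from $H-Z$ by deleting all other edges. Then $X(H')$ is the constant term of $X(H-Z)$, which is zero. Distinct configurations have distinct weights, so $H'$ has no bad configuration. Therefore it has no obstruction.
\end{proof}

\section{A half-integral Erd\H{o}s-P\'osa theorem for even cycles}\label{sec:main}

In the next three lemmas, $G$ is a subcubic signed directed graph and $W$ is a wall in $G$ with no even cycle and with $u\ge4$ columns. By Lemma~\ref{lem:band}(3), we assume that all edges in the band consisting of all levels have sign $0$. Every other band that we consider omits the first level.

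For a band $N$, let $G_N$ be obtained from $G$ by deleting the edges outside $W$ that have an end in $N$. The network $H_N$ consists of $G-V(N)$ together with a source $a_i$ and a sink $b_i$ for each column $C_i$, ordered by index. The edge of $C_i$ leaving $N$ is given the tail $a_i$, and the edge of $C_i$ entering $N$ is given the head $b_i$.

\begin{lemma}\label{lem:close}
Let $R$ be a band with $2k$ levels. If $H_R$ has a half-integral packing of $13k$ obstructions, then $G$ has a half-integral packing of $k$ even cycles.
\end{lemma}
\begin{proof}
We may assume that both paths of each cross in the packing are odd, as otherwise we replace the cross by one of its paths. An obstruction \emph{uses} the column $C_i$ if it contains $a_i$ or $b_i$. Each obstruction uses at most four columns, and each column is used by at most four obstructions. So we can greedily choose $k$ obstructions no two of which use a common column.

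If the $j$th of them is not a cycle, we complete it inside $R$. From the entries corresponding to its sinks, follow the columns up to the $(2j-1)$th level of $R$. Within this level and the next, move to the columns of its sources by Lemma~\ref{lem:band}(2), and follow these to the exits. An even path becomes an even cycle. The added paths preserve the order, so a cross becomes a single cycle, which is even. A vertex of $R$ is used by at most one cycle on account of its column, and by at most one on account of its level.
\end{proof}

Let $\widehat N$ denote the band $N$ extended by $170$ levels at each end. The next lemma disposes of the even cycles in $G_N$, and it does so without deleting vertices near $N$.

\begin{lemma}\label{lem:block}
Suppose that $G$ has no half-integral packing of $k$ even cycles. Let $z=z(13k)$, and assume that $u\ge z+2$. Every band $M$ with $2k+680(z+1)$ levels contains a band $N$ with $\widehat N\subseteq M$ for which the following holds. There is a set $Z$ of at most $z$ vertices, disjoint from $\widehat N$, such that no strong component of $G_N-Z$ meeting $N$ has an even cycle.
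\end{lemma}
\begin{proof}
Let $R$ be the band on the middle $2k$ levels of $M$. By Lemma~\ref{lem:close} and Theorem~\ref{thm:network}, there is a set $Z_0$ of at most $z$ vertices such that $H_R-Z_0$ has no live obstruction. Replacing sources and sinks by their neighbours, we may assume that $Z_0\subseteq V(G)\setminus V(R)$. So $M$ contains bands $L_1$ before $R$ and $L_2$ after $R$ that have $340$ levels each and avoid $Z_0$. Let $N$ run from the second half of $L_1$ through the first half of $L_2$, and let $Z=Z_0\setminus V(N)$. Then $Z$ is disjoint from $\widehat N$.

Two columns avoid $Z_0$. Following them and applying Lemma~\ref{lem:band}(2) in $L_2$, we can join exits of $R$ to any one or two exits of $N$ by disjoint paths in $N-Z_0$. Similarly, any one or two entries of $N$ can be joined to entries of $R$. These paths are even and preserve the order. So a live obstruction in $H_N-Z$ would give a live obstruction in $H_R-Z_0$. Hence $H_N-Z$ has none.

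Suppose that $C$ is an even cycle in a strong component of $G_N-Z$ that meets $N$. In $G_N$, a walk can enter $N$ only at an entry and leave it only at an exit. If $C$ avoids $N$, it is therefore a live obstruction in $H_N-Z$. Otherwise $C$ splits into paths in $N$ from entries to exits and paths in $H_N-Z$ from sources to sinks. The former preserve the order by Lemma~\ref{lem:band}(1). So do the latter, as there is no cross. Since $C$ is a single cycle, there is just one path of each kind. The path in $H_N-Z$ is then even, a contradiction.
\end{proof}

The last lemma will let us reroute an even cycle into one of nine graphs $G_N$. It rests on the fact that a wall can carry out any invertible linear map, even though its paths cannot cross.

\begin{lemma}\label{lem:nine}
Let $N_1,\dots,N_9$ be bands such that $\widehat N_1,\dots,\widehat N_9$ are disjoint, and let $v_i\in V(N_i)$. Let $Z$ be a vertex set that avoids every $\widehat N_i$ and at least three columns. Then the bands $N_i$ and the columns avoiding $Z$ all lie in one strong component $W^*$ of $W-Z$. If a subgraph $G'\supseteq W^*$ of $G$ has an even cycle, then it has one that misses some $v_i$.
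\end{lemma}
\begin{proof}
The first statement follows from Lemma~\ref{lem:band}(1), using the levels just before and after each $N_i$. For the second, suppose that every even cycle of $G'$ contains $v_1,\dots,v_9$. Regard $G'$ as a network without sources and sinks, and let the diagonal entries of $K$ be variables. Then $\Phi=\det K$, and $\bad$ is a nonzero polynomial over $\F_2$ with two properties.
\begin{enumerate}[(i)]
\item It does not involve the nine variables $K_{v_iv_i}$, since every bad configuration covers all the $v_i$.
\item It vanishes whenever the variables are specialized so that $K$ has corank at least three, since by~\eqref{eq:bad} it is a combination of minors that omit one or two rows.
\end{enumerate}
We derive a contradiction by perturbing a suitable matrix of corank three.

Fix three columns avoiding $Z$. We construct three disjoint cycles, called \emph{tracks}, which follow these columns except near the bands $N_i$. In $N_i$ they follow three disjoint paths from entries to exits, one of which contains $v_i$. Such paths exist because $u\ge4$ and $v_i$ lies on a column or on a row between two consecutive columns. The tracks make the necessary changes of column in the three levels on either side of $N_i$, by Lemma~\ref{lem:band}(2).

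This leaves $167$ levels at each end of $\widehat N_i$. In each of them we may add one \emph{rung}, a subpath of a row leading from a track to an adjacent track. The \emph{transfer matrix} of a stretch of the wall counts, modulo two, the paths in the tracks and rungs from each track at its start to each track at its end. A level with a rung from track $j$ to track $j\pm1$ has the transfer matrix $I+E_{j,j\pm1}$, where $E_{j,l}$ denotes a matrix unit. These four matrices generate $\mathrm{GL}_3(\F_2)$, a group of order $168$. So for any $M_i\in\mathrm{GL}_3(\F_2)$, we can add rungs giving the transfer matrix $M_i$ before $N_i$ and $M_i^{-1}$ after it.

The tracks and rungs form a subgraph $T$ of $W^*$. Let $K^0$ be the identity matrix plus the adjacency matrix of $T$, over $\F_2$ and indexed by $V(G')$. Cut the tracks open at their entries to the first level, which makes $T$ acyclic. Let the column vector $y(v)\in\F_2^3$ count the paths from the three cut points to $v$, and let the row vector $y'(v)$ count the paths from $v$ to the three cut points. The transfer matrix around the whole wall is the identity. So the three coordinates of $y$ are independent left null vectors of $K^0$, and those of $y'$ are independent right null vectors. A null vector is determined by its values at the cut points, so $K^0$ has corank exactly three. If $v_i$ lies on track $j$, then
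\[y(v_i)\,y'(v_i)=M_iE_{j,j}M_i^{-1}.\]
By the choice of $M_i$, this can be any idempotent of rank one. We choose the $M_i$ so that these nine products are the matrices $E_{j,j}$ and $E_{j,j}+E_{j,l}$ with $j\ne l$. They form a basis of the space of $3\times3$ matrices.

Now add a variable $\lambda_i$ to $K^0$ at the position $(v_i,v_i)$, and a variable $\mu_e$ at every other position $e$ of $G'$. Apply constant row and column operations that turn $K^0$ into an identity block and a $3\times3$ zero block, using the null vectors above for the latter. The Schur complement of the first block of the perturbed matrix is a $3\times3$ matrix of power series without constant term. Its linear part in the $\lambda_i$ is $\sum_i\lambda_i\,y(v_i)y'(v_i)$, which is an invertible linear function of $(\lambda_1,\dots,\lambda_9)$. By the formal implicit function theorem, there are power series $\lambda_i(\mu)$ for which the Schur complement vanishes.

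With these values the perturbed matrix has corank three, so $\bad$ vanishes on it by (ii). But by (i), $\bad$ involves only the other entries, and these are algebraically independent. Hence $\bad=0$, a contradiction.
\end{proof}

For a positive integer $k$, we set
\[z=z(13k),\qquad u=9z+4,\qquad w(k)=ku+9(2z+1)\bigl(2k+680(z+1)\bigr)+1,\]
and $t(k)=2f_{wall}(w(k))$. Note that $w(k)=2^{O(k)}$ and that $t$ is nondecreasing.

\begin{proposition}\label{prop:split}
Let $G$ be a subcubic signed directed graph with no half-integral packing of $k$ even cycles. Then for some set $Z$ of at most $t(k)$ vertices, the number of strong components of $G-Z$ having an even cycle is different from one.
\end{proposition}
\begin{proof}
Suppose not. Take a cylindrical wall of order $w=w(k)$ as in Lemma~\ref{lem:haven}. It contains $k$ disjoint $(u,w)$-walls, and one of them, say $W$, has no even cycle. Switch as at the start of this section.

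After its first level, $W$ has $9(2z+1)$ disjoint bands $M_i$ of the size required in Lemma~\ref{lem:block}. That lemma gives a band $N_i$ and a set $Z_i$ for each of them. Draw an edge from $i$ to $j\ne i$ if $Z_i$ meets $M_j$. This auxiliary graph has out-degrees at most $z$, so it is $(2z+1)$-colourable and has an independent set of size nine. We may assume that this set is $\{1,\dots,9\}$.

Then $Z=Z_1\cup\dots\cup Z_9$ avoids $\widehat N_1,\dots,\widehat N_9$, and $\abs Z\le9z<w/2$. At least three columns of $W$ avoid $Z$. Let $W^*$ be as in Lemma~\ref{lem:nine}. By Lemma~\ref{lem:haven}, some even cycle $C$ lies in the same strong component of $G-Z$ as $W^*$. We will find an even cycle in the strong component of $G_{N_i}-Z$ containing $W^*$, for some $i\le9$. This contradicts the choice of $Z_i$.

Suppose first that $C$ is disjoint from $W^*$. In $G-Z$, take a shortest path from $W^*$ to $C$ and a shortest path from $C$ to $W^*$. Each has only one vertex in $W^*$, so some $N_i$ avoids both. Then $C$ itself is the required cycle.

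Suppose now that $C$ meets $W^*$. Choose an even cycle $C'$ in $C\cup W^*$ with as few edges outside $W^*$ as possible. It meets $W^*$, and every even cycle of $G'=C'\cup W^*$ contains all edges of $C'$ outside $W^*$. If, for each $i\le9$, the cycle $C'$ had an edge outside $W$ with an end $v_i$ in $N_i$, then every even cycle of $G'$ would contain $v_1,\dots,v_9$. This is excluded by Lemma~\ref{lem:nine}. So $C'\subseteq G_{N_i}-Z$ for some $i$, and $C'$ is the required cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:signs}, it suffices to consider a subcubic signed directed graph $G$. Let $\nu$ be the largest size of a half-integral packing of even cycles in $G$, and let $\tau(G)$ be the least size of a vertex set meeting all even cycles. If $\nu=0$, then $\tau(G)=0$. For $\nu\ge1$, we prove by induction on $\nu$ that
\[\tau(G)\le(2\nu-1)\,t(\nu+1).\]

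Apply Proposition~\ref{prop:split} with $k=\nu+1$ to obtain a set $Z$. If $G-Z$ has no even cycle, then $\tau(G)\le t(\nu+1)$. Otherwise, $j\ge2$ of its strong components have even cycles. Their packing numbers $\nu_1,\dots,\nu_j$ are positive and sum to at most $\nu$. By induction,
\[\tau(G)\le t(\nu+1)+\sum_{i=1}^j(2\nu_i-1)\,t(\nu+1)\le(2\nu-1)\,t(\nu+1).\]
So the theorem holds with $f(k)=2k\,t(k)=4k\,f_{wall}(w(k))$.
\end{proof}

\section{Discussion}\label{sec:discussion}

Theorems~\ref{thm:odd} and~\ref{thm:main} show that directed cycles of either parity have the half-integral Erd\H{o}s-P\'osa property, and the examples in~\cite{KKKX,GKKW} show that neither class has the integral one. Our proof depends on the fact that the number of cycles of a permutation is, modulo two, a quadratic function of the permutation matrix. We know no substitute for this fact for other moduli, and this paper does not address them. The following case of the question in~\cite{KKKX} is the closest to ours.

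\begin{question}
For $m\ge3$, do directed cycles of length divisible by $m$ have the half-integral Erd\H{o}s-P\'osa property?
\end{question}

Our bound is large for two reasons. One is the function $f_{wall}$. Campos et al.~\cite{Campos} have announced a polynomial bound for the directed grid theorem. A polynomial bound for the version in Theorem~\ref{thm:grid} would give $f(k)=2^{O(k)}$. The other is the last case in the proof of Lemma~\ref{lem:rank}, where $X_4$ restricts to a product of two forms of degree two. This is the only step of Theorem~\ref{thm:network} that loses more than a polynomial.

\begin{question}
Does Theorem~\ref{thm:network} hold with a polynomial function $z$? Does Theorem~\ref{thm:main} hold with a polynomial function $f$?
\end{question}

Finally, Theorems~\ref{thm:odd} and~\ref{thm:quarter} come with algorithms that run in polynomial time for fixed $k$. We obtain our packing by factoring a monomial, and we do not know how to do that efficiently.

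\begin{question}
For fixed $k$, can one of the two outcomes of Theorem~\ref{thm:main} be found in polynomial time?
\end{question}

\end{document}
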